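# The comparison map of a Noetherian commutative ring spectrum is a homeomorphism

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Dell'Ambrogio and Stevenson [DS, Theorem 1.1] attach to a central 2-ring $\mathcal R$ of a tensor triangulated category $\mathcal T$ a continuous map
$$\rho^{\mathcal R}\colon \operatorname{Spc}\mathcal T\to\operatorname{Spec}\mathcal R,$$
generalizing Balmer's comparison map $\rho$ [Ba10]. They prove that it is a homeomorphism for perfect complexes over an ordinary graded commutative ring. We prove the same for ring spectra under a Noetherian hypothesis.

**Previous results.** Suppose that $\mathcal T$ is generated by its unit and that $\operatorname{End}^*(\mathbb 1)$ is Noetherian. The expectation that thick subcategories are then classified by $\operatorname{Spec}^h\operatorname{End}^*(\mathbb 1)$ goes back to Hovey–Palmieri–Strickland [HPS, §6].

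The map $\rho$ is known to be surjective (Balmer [Ba10]), a quotient map (Sanders [Sa]), and a homeomorphism whenever it is bijective (Lau [La]). The best general injectivity theorems I know assume either regularity (Dell'Ambrogio–Stanley [DSt]) or that $\mathcal T=\operatorname{Perf}(A)$ for a *rational* $\mathbb E_\infty$-ring $A$ (Mathew [Ma]). Other results treat particular families, for example [BCR, BCHNP].

**Theorem A.** *Let $A$ be any $\mathbb E_\infty$-ring with $\pi_*A$ Noetherian. Then*
$$\rho\colon\operatorname{Spc}\operatorname{Perf}(A)\to\operatorname{Spec}^h\pi_*A$$
*is a homeomorphism, and $\operatorname{supp}x=\rho^{-1}V(\operatorname{Ann}\pi_*x)$ for every perfect $x$. Thus thick subcategories of $\operatorname{Perf}(A)$ correspond to specialization-closed subsets of $\operatorname{Spec}^h\pi_*A$.*

There is no assumption on regularity, characteristic, connectivity or chromatic height. For example, Theorem A applies to $C^*(X;\mathbb F_p)$ for every space $X$ with Noetherian mod $p$ cohomology.

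For the multigraded version, let $\mathcal T$ be the homotopy category of a small stably symmetric monoidal $\infty$-category $\mathcal C$. Let $L\colon G\to\mathcal C$ be a symmetric monoidal functor from a discrete abelian group. Any family of line bundles on a stack gives such a functor, as do the twists of a $G$-graded $\mathbb E_\infty$-ring. Let $\mathcal R$ be the central 2-ring on the objects $\Sigma^jL(\gamma)$.

**Theorem B.** *Suppose that $R=\bigoplus_{j,\gamma}\operatorname{Hom}(\Sigma^j\mathbb 1,L(\gamma))$ is Noetherian.*

1. *If $\mathcal R$ generates $\mathcal T$ as a thick subcategory, then $\rho^{\mathcal R}$ is a homeomorphism.*
2. *If $\mathcal T$ is merely rigid, then $\rho^{\mathcal R}$ is a quotient map with connected fibres.*

The main step also gives a result with no finiteness hypothesis.

**Theorem C.** *For every $\mathbb E_\infty$-$\mathbb F_p$-algebra $A$, exactly one homological prime, and hence exactly one Balmer prime, lies over each minimal homogeneous prime of $\pi_*A$.*

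The proofs use the enhancement. I make no claim about unenhanced categories or about localizing subcategories. At primes of residue characteristic zero I quote Mathew's theorem.

**Method and credits.** We compare two points of the spectrum one algebra cell at a time. Dyer–Lashof operations turn each obstruction into functions on a cover (§5). A pencil over $\mathbb P^1$ shows that suitable combinations of these functions descend (§4).

Killing homotopy classes by commutative cells follows [Ma] and [BSY]. Section 3 adapts an argument of Hopkins–Smith [HS]. Section 4 uses J. Smith's idempotents [Rav, Appendix C] and Ranicki's finite domination argument [Ran]. The argument for nonvanishing in §5 is modelled on [DHS].

**Conventions.** A *ring* is an $\mathbb E_4$-ring, so its modules form a rigidly-compactly generated tensor triangulated category. *Commutative* means $\mathbb E_\infty$. A nonzero ring $Q$ is *primary* if every homogeneous element of $\pi_*Q$ is a unit or nilpotent.

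We use Burklund's theorem [Bu, Theorem 1.4 and its footnote]: if $Q$ is an $\mathbb E_{m+1}$-ring with $m\ge2$, and $r\in\pi_*Q$ has even degree, then $Q/r^{2j}$ is an $\mathbb E_n$-$Q$-algebra for $n\le m$ and $j>n$.

## 2. Points

A *point* $B$ of a ring $Q$ is a homological prime of $\operatorname{Perf}(Q)$, that is, a maximal proper Serre $\otimes$-ideal of its Freyd envelope. We recall the following from [Ba20a, Ba20b].

A point gives a homological tensor functor $X\mapsto\bar X$ from $Q$-modules to a locally coherent abelian category. This functor preserves filtered colimits and has flat values. The finitely presented objects of the target have no nontrivial Serre $\otimes$-ideal. There is a module $E_B$ such that $\bar E_B$ is the injective hull of $\bar{\mathbb 1}$, and
$$[X,E_B]=\operatorname{Hom}(\bar X,\bar E_B).$$

Points surject onto Balmer primes. They restrict along ring maps, compatibly with the vanishing of maps between perfect modules.

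A map is *zero*, *monic* or *nilpotent at $B$* if its image under this functor is zero, monic or $\otimes$-nilpotent. Write $\operatorname{Mon}(B)$ for the maps $\mathbb 1\to w$, with $w$ perfect, that are monic at $B$.

For $a\colon\mathbb 1\to w$ with $w$ perfect, the map $s\colon\mathbb 1\to\operatorname{cone}(a^\vee)$ satisfies $s\otimes a=0$, and $s$ is monic at $B$ exactly when $a$ is zero at $B$. Every object of the Freyd envelope is the image of a map of perfect modules. By maximality, $\operatorname{Mon}(B)\subseteq\operatorname{Mon}(B')$ therefore implies $B=B'$.

The next lemma is essentially due to Balmer.

**Lemma 2.1.**

(a) *Every map $s\colon\mathbb 1\to Y$ is either monic or nilpotent at $B$. Tensor products of monic maps are monic. If a perfect module $x$ is nonzero at $B$, then its coevaluation is monic and $\bar x\otimes-$ is faithful.*

(b) *If all finite tensor products of members of a set of maps $\mathbb 1\to Y_i$ are nonzero, then these maps are simultaneously monic at some point. In particular, a map out of $\mathbb 1$ that is nilpotent at every point is $\otimes$-nilpotent.*

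(c) *Let $Q\to Q'$ be a ring map and let $B'$ lie over $B$. A map $Q\to Y$ is monic at $B$ if and only if its base change is monic at $B'$. If $Q'\to Y'$ is monic at $B'$, then the composite $Q\to Y'$ is monic at $B$.*

(d) *If a perfect $Q'$-module is nonzero at $B$ as a $Q$-module, then it is nonzero at some point over $B$.*

(e) *Given maps $F\leftarrow Q\to F'$ of commutative rings, points of $F$ and $F'$ over the same point of $Q$ lift to a common point of $F\otimes_QF'$.*

*Proof.* Let $S$ be a set of maps out of $\mathbb 1$ closed under tensor products. By flatness, the finitely presented objects $M$ with $M\otimes s=0$ for some $s\in S$ form a Serre $\otimes$-ideal. It contains every finitely presented subobject of $\ker s$, for $s\in S$.

In the residue category, this gives the dichotomy in (a). The rest of (a) follows from flatness and the fact that $x$ is a retract of $x^{\otimes n}\otimes(x^\vee)^{\otimes(n-1)}$. For (b), form this ideal in the Freyd envelope. It is proper, and any maximal ideal containing it is a suitable point.

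For (c), write $Y$ as a filtered colimit of perfect modules. The second assertion follows because $Q'\to Y'$ factors through $Q'\otimes_QY'$.

For (d), apply (b) to the coevaluation of the module and the base change of $\operatorname{Mon}(B)$. For (e), apply (b) to the maps $s\otimes_Qs'$, with $s,s'$ monic at the given points. These are nonzero by (a) and (c). ∎

If $r\in\pi_*Q$, then $r^2$ kills $Q/r$. So either $r$ is invertible at $B$, or $r^2$ is zero at $B$. The second case occurs exactly when $r$ belongs to the prime ideal of $\pi_*Q$ under $B$.

## 3. A descent lemma

In §§3–4, $Q$ is a nonzero ring in which the prime $p$ is nilpotent. We use the following consequence of the binomial theorem.

$(*)$ If $p$ and $a-b$ are nilpotent and $ab=ba$, then $a^q=b^q$ for all large powers $q$ of $p$.

**Lemma 3.1.** *Let $D$ be an associative algebra in the homotopy category of $Q$-modules. Assume that the fibre $\iota\colon I\to\mathbb 1$ of its unit is $\otimes$-nilpotent. Let $\phi\in\pi_*D$ have even degree, with $\phi\otimes1-1\otimes\phi$ nilpotent in $\pi_*(D\otimes D)$. Then some power of $\phi$ comes from $\pi_*Q$.*

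*Proof.* Say $\iota^{\otimes n}=0$. Call a graded self-map $f$ of $X$ a *$\phi$-map* if $f\otimes D=X\otimes\phi^q$ for some power $q$ of $p$, where $\phi$ acts by right multiplication.

Let $f,f'$ be $\phi$-maps of $X,X'$ with the same $q$. For $\alpha\colon X\to X'$ put $\delta\alpha=f'\alpha-\alpha f$. Then $\delta\alpha\otimes D=0$, so $\delta\alpha$ factors through $X'\otimes\iota$. Since $f'\otimes I$ is again a $\phi$-map, iteration shows that $\delta^n\alpha$ factors through $X'\otimes\iota^{\otimes n}=0$. By $(*)$, large $p$-power iterates of $f,f'$ commute with $\alpha$.

Applying this to idempotents shows that retracts inherit $\phi$-maps. For cones, extend the commuting iterates to a self-map $f''$ of $\operatorname{cone}\alpha$. The difference between $f''\otimes D$ and the corresponding power of $\phi$ has square zero, because it belongs to an endomorphism of a triangle vanishing on the other two vertices. By $(*)$, an iterate of $f''$ is a $\phi$-map.

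So the modules admitting a $\phi$-map form a thick subcategory. It contains every $D\otimes Y$, since $\phi^q\otimes1=1\otimes\phi^q$ for large $q$. Hence it contains $\operatorname{cone}(\iota^{\otimes n})$ and its retract $\mathbb 1$. A $\phi$-map of $\mathbb 1$ is the required element. ∎

The hypothesis on $\iota$ holds for $D=\operatorname{End}_Q(x)$ when $x$ is perfect and nonzero at every point.

## 4. The pencil argument

For a finitely generated projective $\mathbb Z_{(p)}[\Sigma_n]$-module $P$, put $S_P(w)=P\otimes_{\Sigma_n}w^{\otimes n}$. This is defined by splitting an idempotent.

**Lemma 4.1.** *For every perfect $w$ there is a $P\neq0$ with $S_P(w)=0$.*

*Proof.* We may assume that $w$ is a finite cell module, with $a$ even and $b$ odd cells. All hook lengths of the partition
$$\big(k(p-1),\ldots,2(p-1),p-1\big)$$
are prime to $p$. So its Young idempotent lies in $\mathbb Z_{(p)}[\Sigma_n]$ and defines a nonzero projective $P$.

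For large $k$ the diagram contains the box $(a+1,b+1)$. Then $S_P$ kills $\mathbb Q^{a|b}$ [De, 1.9], hence also $\mathbb Z_{(p)}^{a|b}$, hence also the sum of the cells of $w$. Now apply $S_P$ to $w$ as a filtered module. The result has a finite filtration with zero associated graded. ∎

Call a perfect module $w$ *constant* if each $S_P(w)$ is zero at every point or at no point. Tensor powers of constant modules are constant, since induction preserves projectivity.

**Proposition 4.2.** *Let $w$ be constant and let $g,h\colon\mathbb 1\to w$. Suppose that at every point $B$ the map $g$ is monic and $\bar h=\phi_B\bar g$ for some $\phi_B\in\operatorname{End}(\bar{\mathbb 1})$. Then some $r\in\pi_0Q$ is nilpotent at exactly the points where $h$ is nilpotent.*

*In particular, if $Q$ is primary, then $h$ is nilpotent at every point or at none.*

The condition $\bar h=\phi_B\bar g$ says that the composite of $h$ with $w\to\operatorname{cone}g$ is zero at $B$. It holds whenever $g$ is monic and $g\otimes h=h\otimes g$.

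*Proof.* Choose a power $q\ge2$ of $p$ that is zero in $Q$. Put $v=w^{\otimes q}$, $G=g^{\otimes q}$ and $H=h^{\otimes q}$. Choose $P\ne0$ with $S_P(v)=0$ and with $n$ minimal. Let $S$ be the functor given by the restriction of $P$ to $\Sigma_{n-1}$. By minimality and constancy, $S(v)$ is nonzero at every point.

After any base change, we have:

$(\dagger)$ If $\psi\colon\mathbb 1\to v$ is monic at a point, then $S(\operatorname{cone}\psi)$ is zero there.

Indeed, the representation induced from $(\operatorname{coker}\bar\psi)^{\otimes(n-1)}$ is a subquotient of $\bar v^{\otimes n}$, and $P\otimes_{\Sigma_n}-$ is exact.

Over $Q[t]=Q\otimes\Sigma^\infty_+\mathbb N$, set
$$\psi=H-t^qG,\qquad x=S(\operatorname{cone}\psi).$$

*Step 1: $x$ is perfect over $Q$.* Over $Q[s]$ put $x'=S(\operatorname{cone}(s^qH-G))$. It agrees with $x$ after setting $s=t^{-1}$, and $x'/s=0$ by $(\dagger)$.

For any $Q$-module $M$, the module $x'\otimes_{Q[s]}M[[s]]$ is $s$-complete and zero modulo $s$, so it is zero. Hence $x\otimes_{Q[t]}M((s))=0$. There is a natural cofibre sequence of $Q[t]$-modules
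$$M[t]\to M((s))\to\operatorname{Hom}_Q(Q[t],M),$$
whose second map is adjoint to taking the coefficient of $s$. Writing $x^\vee$ for the $Q[t]$-dual, we obtain
$$\operatorname{Hom}_Q(x^\vee,M)\simeq x\otimes_{Q[t]}\operatorname{Hom}_Q(Q[t],M)\simeq\Sigma x\otimes_QM.$$
Thus $x^\vee$ is compact over $Q$, and so is its $Q$-dual $\Sigma x$.

*Step 2: $x$ is nonzero at every point $B$ of $Q$.* Let $E=E_B$. The scalar $\phi_B$ gives a map $\phi\colon E\to E$. The defining property of $E$ and duality give
$$h\otimes E=g\otimes\phi,\qquad (g\otimes h-h\otimes g)\otimes E=0.$$
Make $M=E\otimes_QE$ a $Q[t]$-module, with $t$ acting by $\phi$ on the first factor. Put $\alpha=h-tg$. Then $\alpha\otimes_{Q[t]}M$ is null as a $Q$-linear map.

Two $Q[t]$-linear maps that are null over $Q$ compose to zero. To see this, use the standard triangle $N[t]\to N[t]\to N\to\Sigma N[t]$ for the source $N$. The first map factors through $\Sigma N[t]$, and the second kills all maps from induced modules.

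Expand $H=(tg+\alpha)^{\otimes q}$ and tensor with $M$. The terms with at least two factors $\alpha$ vanish. The $q$ terms with one such factor agree, because $g\otimes\alpha-\alpha\otimes g=g\otimes h-h\otimes g$ vanishes on the second factor $E$. Since $q=0$ in $Q$, we get $\psi\otimes_{Q[t]}M=0$.

So $v[t]\to\operatorname{cone}\psi$ becomes a split monomorphism after tensoring with $M$. The same holds for its tensor powers and their summands. Therefore $S(v)\otimes_QM$, which is nonzero at $B$, is a retract of $x\otimes_{Q[t]}M$. The latter is the cone of an endomorphism of $x\otimes_QM$. Hence $x$ is nonzero at $B$.

*Step 3.* By $(\dagger)$ and Lemma 2.1(b), applied to $\psi$ and the coevaluation of $x$, we have $\psi^{\otimes k}\otimes_{Q[t]}x=0$ for some $k$. At a point $B$ of $Q$, this map is $\bar G^{\otimes k}\otimes(\phi_B^q-t^q)^k$. Hence
$$(t^q-\phi_B^q)^k=0\quad\text{on }\bar x.$$
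Thus $(t^q\otimes1-1\otimes t^q)^{2k}$ vanishes on $x\otimes_Qx$ at every point, and is therefore nilpotent.

By Lemma 3.1, a power of $t$ acts on $x$ as some $r\in\pi_0Q$. Since $\bar x\otimes-$ is faithful, $r$ is nilpotent at $B$ exactly when $\phi_B$ is, that is, exactly when $h$ is. ∎

## 5. When a class can be killed

Let $\Theta$ be the set of composites of Dyer–Lashof operations $Q^i$ (and $\beta Q^i$ for odd $p$), including the identity. We use the following facts [BMMS, Theorems III.1.1 and IX.2.1].

- The operations are additive, satisfy the Cartan formula, and commute up to sign with suspension.
- The $p$th power of an even class, or of any class if $p=2$, is such an operation.
- The homotopy of the free commutative $\mathbb F_p$-algebra $\mathbb F_p\{b\}$ is free graded-commutative (polynomial if $p=2$) on certain classes $\theta(b)$.

Write $F/\!/b=F\otimes_{\mathbb F_p\{b\}}\mathbb F_p$.

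**Proposition 5.1.** *Let $F$ be a commutative $\mathbb F_p$-algebra and let $b\in\pi_dF$. If $\theta(b)$ is nilpotent at $B$ for every $\theta\in\Theta$, then $F/\!/b$ has a point over $B$.*

*Proof.* By Lemma 2.1(c,d), we may take $F=\mathbb F_p\{b\}$, and must show that $F\to\mathbb F_p$ is monic at $B$. Grade $F$ by weight, with $b$ in weight one. Every class of positive weight is nilpotent at $B$.

We use graded Nakayama: $\mathbb F_p\otimes_F-$ detects equivalences of modules in nonnegative weights, and does so up to any given weight.

*Step 1: every class $x\in\pi_eF$ of positive weight is zero at $B$.* We make constructions over $U=\mathbb F_p\{x\}$, with $x$ now of weight one, and then base change to $F$. In weights below $p$, $\pi_*U$ is free graded-commutative on $x$. Put $v=\operatorname{cone}x$.

Suppose first that $p$ is odd and $e$ is even. Put $N(x)=v$. Its homotopy vanishes in weights $1$ and $2$, so $x\cdot\mathrm{id}_v=0$. Since $v$ is nonzero at $B$, the class $x$ is zero at $B$.

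Now suppose that $p=2$ or $e$ is odd. Put $N_j=\operatorname{Sym}^jv$ for $j<p$, and $N=N(x)=N_{p-1}$. After applying $\mathbb F_p\otimes_U-$, the module $N_j$ has basis $1,c,\ldots,c^j$, where $c$ has weight one and degree $e+1$. Nakayama gives three facts.

1. The cofibre $N_j/N_{j-1}$ is a single cell of weight $j$.
2. The transfer followed by $v\to\Sigma^{e+1}U$ gives a map $N\to\Sigma^{e+1}N_{p-2}$, inducing $c^j\mapsto jc^{j-1}$. Its fibre is $U$.
3. The natural map $N\to\mathbb F_p$ is an equivalence in weights below $p$.

If $N$ were zero at $B$, the connecting maps from (1), for $j=p-1$, and from (2) would both be invertible at $B$. Their composite is a class of weight $p$ in $\pi_*U$, and so is nilpotent at $B$. Hence $N$ is nonzero at $B$.

Let $i$ be the inclusion of the bottom cell of $N$, and $\pi$ the projection to its top cell. By (3), $x\cdot\mathrm{id}_N$ vanishes on $N_{p-2}$. So it equals $\alpha\pi$ for some $\alpha\in\pi_*N$ of weight $p$. Taking traces gives
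$$\pi\alpha=\pm x\dim N=0,$$
since $\dim N=p=0$ in the weight-zero part $\mathbb F_p$.

So $\alpha$ lifts to $N_{p-2}$. The module $N_{p-2}/N_0$ has no homotopy in weight $p$, because $\pi_*U$ vanishes in weights $2,\ldots,p-1$. We conclude that
$$x\cdot\mathrm{id}_N=x'\,i\pi,\qquad xi=0,\tag{5.1}$$
where $x'\in\pi_*U$ has weight $p$ and degree $pe+p-1$. This degree is odd if $p$ is odd, so we can iterate.

Put $x_0=x$ and $x_{n+1}=x_n'$. Let $W_n=N(x_0)\otimes\cdots\otimes N(x_{n-1})$, with bottom cell $i_n$ and top projection $\pi_n$. By (5.1),
$$x\cdot\mathrm{id}_{W_n}=\pm x_n\,i_n\pi_n.\tag{5.2}$$
This map becomes zero in $W_{n+1}$. So $W_n\to W_{n+1}$ extends over $v\otimes W_n$. By induction, $i_n$ factors through the $n$th tensor power of $\mathbb 1\to v$.

Suppose that $x$ is not zero at $B$. Then $\mathbb 1\to v$ is not monic at $B$, so it is nilpotent there, and some $i_n$ is zero at $B$. Since $W_n$ is nonzero at $B$, (5.2) makes $x$ zero at $B$, a contradiction.

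*Step 2.* We have $\mathbb F_p\otimes_F\mathbb F_p=\mathbb F_p\{c\}$, where $c$ is now the suspension of $b$. List its exterior generators, its polynomial generators, and the iterated $p$th powers of the latter, as $\theta_j(c)$. The monomials in these classes with exponents at most $1$ in the exterior case, and at most $p-1$ otherwise, form a basis.

Each $\theta_j(b)$ has positive weight, which gives a unital map $\operatorname{cone}\theta_j(b)\to\mathbb F_p$. After applying $\mathbb F_p\otimes_F-$, it sends the top cell to $\pm\theta_j(c)$. Multiplying these maps gives
$$\bigotimes_jN(\theta_j(b))\longrightarrow\mathbb F_p,$$
which is an equivalence by Nakayama.

By Step 1, each $\mathbb 1\to\operatorname{cone}\theta_j(b)$ is monic at $B$. So are its symmetric powers of exponent below $p$, and so is the unit of the displayed tensor product. ∎

## 6. Primary algebras over $\mathbb F_p$

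Let $\Bbbk$ be the commutative differential graded algebra $\mathbb F_p[u^{\pm1}]$, with $|u|=2$. In this section, unmarked tensor products of rings are over $\Bbbk$.

**Theorem 6.1.** *Let $A$ be a commutative $\Bbbk$-algebra and $Q$ a primary $\mathbb E_6$-$A$-algebra. Then all points of $Q$ restrict to the same point of $A$.*

*Proof.*

**Step 1: a primary product.** We construct a primary ring $Q'$ under $Q\otimes Q$ such that:

(i) every pair of points of $Q$ lifts to a point of $Q'$;

(ii) some point of $Q'$ restricts to a *diagonal* point of $A\otimes A$, meaning one obtained by restriction along $A\otimes A\to A$.

Let $k$ be a maximal subfield of $\pi_0Q$. By maximality and Hensel's lemma, the residue field of $\pi_0Q$ is purely inseparable over $k$. So every homogeneous element of $\pi_*Q$ has a $p^e$th power in $k[u^{\pm1}]$, for some $e$.

Choose a transcendence basis $(t_j)$ of $k/\mathbb F_p$. The elements $d_j=t_j\otimes1-1\otimes t_j$ form a regular sequence in $k\otimes_{\mathbb F_p}k$, with zero-dimensional quotient. Let $O$ be the localization of $(k\otimes_{\mathbb F_p}k)/(d_j^{14})_j$ at the diagonal prime. Its maximal ideal is nil.

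Let $Q'$ be the corresponding localization of the tensor product, over $Q\otimes Q$, of Burklund's $\mathbb E_4$-algebras $(Q\otimes Q)/d_j^{14}$. This is a ring, since modules over $Q\otimes Q$ are $\mathbb E_5$-monoidal.

For $Q$-modules $w,w'$, the homotopy of $w\otimes_\Bbbk w'$ is free over $k\otimes_{\mathbb F_p}k$. Base change to $Q'$ therefore tensors it with $O$. This has two consequences. First, every homogeneous element of $\pi_*Q'$ has a power in $O[u^{\pm1}]$, so $Q'$ is primary. Second, the external product of nonzero classes in $w,w'$ stays nonzero over $Q'$. Lemma 2.1(b) then gives (i).

For (ii), restrict a point of $Q$ along the $\mathbb E_5$-map $Q\otimes Q\to Q$. At the resulting point, all $d_j$ are zero and all the elements we inverted are invertible. So $Q'$ is nonzero there, and Lemma 2.1(d) applies.

Let $Z$ be the set of points of $A\otimes A$ that come from $Q'$.

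**Step 2: the induction.** Present $A$ as a transfinite cell $\mathbb E_1$-$\Bbbk$-algebra
$$\Bbbk=R_0\to R_1\to\cdots\to R_\lambda=A.$$
Here $R_{i+1}$ is obtained by attaching one cell along some $\beta\in\pi_dR_i$. Let $A_i$ be the free commutative $\Bbbk$-algebra on the $\mathbb E_1$-algebra $R_i$. Then $A_{i+1}=A_i/\!/\beta$, and each $A_i$ maps to $A$. Put
$$T_i=(A\otimes A)\otimes_{A_i\otimes A_i}A_i.$$

*Claim: $T_i$ is nonzero at every point of $Z$.*

The claim for $i$ makes all points of $Z$ restrict to diagonal points of $A_i\otimes A_i$. By (i), all points of $Q$ then restrict to a single point $y$ of $A_i$, and **$Z$ restricts to a single point of $A_i\otimes A_i$**.

For $i=\lambda$ this proves the theorem. Indeed, $A_\lambda\to A$ has an $\mathbb E_1$-section, so every map of perfect $A$-modules is base changed from $A_\lambda$.

The claim is trivial for $i=0$, and it passes to limit ordinals because the units remain monic. Assume it for $i$.

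An $A\otimes A$-algebra map $T_i\to F$ is a path $\gamma$ between the left and right maps $A_i\to F$. We regard $F$ as an $A_i$-algebra through the left map. The two nullhomotopies of $\beta$, joined by $\gamma$, give a class $\chi(\gamma)\in\pi_{d+1}F$. For the universal class $\chi\in\pi_{d+1}T_i$, we have $T_{i+1}=T_i/\!/\chi$.

Changing $\gamma$ by a loop changes $\chi(\gamma)$ by the image of that loop under evaluation at $\beta$,
$$\delta\colon\pi_1\operatorname{Map}_{\mathbb E_\infty}(A_i,F)\to\pi_{d+1}F.$$

The image of $\delta$ is a $\pi_0F$-submodule. To see this, note that loops are lifts of the $\mathbb E_1$-map $R_i\to F$ to $F^{S^1}$. As an augmented $\mathbb E_1$-algebra, $F^{S^1}$ is the trivial square-zero extension $F\oplus\Sigma^{-1}F$. Scaling the second summand by an element of $\pi_0F$ is an algebra endomorphism over $F$, and it scales $\delta$.

**Step 3: linear equations.** Fix finitely many operations in $\Theta$. Raise each to a suitable $p$-power and multiply it by a power of $u$. This gives additive operations $\theta_1,\ldots,\theta_n\colon\pi_{d+1}\to\pi_0$ of a common weight $q$. In $F[t]$, the Cartan formula gives
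$$\theta_j(tb)=t^q\theta_j(b),\tag{6.1}$$
because $t$ comes from the discrete ring $\mathbb F_p[t]$. Write $\theta=(\theta_1,\ldots,\theta_n)$.

Consider commutative $A_i$-algebras $F$ equipped with a point over $y$. Let $\kappa(F)$ be the residue field of $\pi_0F$ at that point. Let $H(F)\subseteq\kappa(F)^n$ be the linear span of $\theta(\operatorname{im}\delta)$.

Choose such a pair $(F_0,B_0)$ with $\dim H(F_0)$ maximal. After localizing, $\pi_0F_0\to\kappa(F_0)$ is onto. By maximality, every point-preserving $A_i$-algebra map $F_0\to F$ satisfies
$$H(F)=\kappa(F)\otimes_{\kappa(F_0)}H(F_0).$$
Let $\ell$ be a row of the reduced echelon matrix with kernel $H(F_0)$, and lift its entries to $\pi_0F_0$. By uniqueness of reduced echelon form, the image of $\ell$ in $\kappa(F)^n$ does not depend on the map $F_0\to F$.

Put
$$C=T_i\otimes_{A_i}F_0=(A\otimes A)\otimes_{A_i\otimes A_i}F_0,\qquad \psi=\ell(\theta(\chi))\in\pi_0C.$$
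Call a point of $C$ *good* if it lies over $B_0$. By Lemma 2.1(e), every point of $Z$ lifts to a good point.

**Step 4: $\psi$ is nilpotent at all good points over $Z$.** Consider a point of $C\otimes_{A\otimes A}C$ whose two restrictions are good. In its residue field, the two copies of $\ell$ agree. The two copies of $\chi$ differ by an element of $\operatorname{im}\delta$, and $\ell$ kills $\theta(\operatorname{im}\delta)$. So $\psi\otimes1-1\otimes\psi$ is nilpotent at that point.

By Lemma 2.1(b), there are a map $s\colon F_0\to w$ in $\operatorname{Mon}(B_0)$ and a power $m$ of $p$ with
$$\psi^ms\otimes s=s\otimes\psi^ms\quad\text{in }\pi_0(W\otimes_{A\otimes A}W),\qquad W=C\otimes_{F_0}w.$$

As an $A\otimes A$-module, $W$ is base changed from $A_i\otimes A_i$. It is therefore a filtered colimit of base changes of perfect $A_i\otimes A_i$-modules. At some stage $v$, the classes $s$ and $\psi^ms$ lift to maps $g,h\colon\mathbb 1\to v$ with $g\otimes h=h\otimes g$.

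Over $C$, the map $s$ factors through $g$, and $h\otimes s=g\otimes\psi^ms$. So at every good point, $g$ is monic and $\bar h=\psi^m\bar g$.

The base change of $v$ to $Q'$ is constant, because $Z$ restricts to a single point of $A_i\otimes A_i$. Proposition 4.2 now shows that $\psi$ is nilpotent at all good points over $Z$, or at none.

The constant path gives a map $C\to A\otimes_{A_i}F_0$ that kills $\chi$, and hence $\psi$. By (ii) and Lemma 2.1(e), it provides a good point over $Z$ at which $\psi$ is zero. So the first alternative holds.

**Step 5: solving the equations.** Take $\zeta\in Z$ and a good point over it. Applying Step 4 to every row $\ell$ gives $\theta(\chi)\in H(C)$. After localizing $C$, we can write
$$\theta(\chi)=\sum_a\mu_a\theta(b_a)\quad\text{in }\kappa(C)^n,\qquad \mu_a\in\pi_0C,\quad b_a\in\operatorname{im}\delta.$$

Adjoin polynomial variables $t_a$ to $C$. The Koszul module on the elements $t_a^q-\mu_a$ is nonzero and free over $C$. By Lemma 2.1(d), our point lifts to one where all these elements are nilpotent.

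Change the path $\gamma$ by a loop whose $\delta$-value is $-\sum_at_ab_a$. By (6.1), the new path $\gamma'$ has $\theta(\chi(\gamma'))=0$ in the residue field. So $T_i$ has a point over $\zeta$ at which the chosen operations on $\chi$ are all nilpotent.

This holds for every finite subset of $\Theta$. Apply Lemma 2.1(b) to the base change of $\operatorname{Mon}(\zeta)$ and the maps $T_i\to T_i/\vartheta(\chi)^2$, for $\vartheta\in\Theta$. We get a point over $\zeta$ at which every $\vartheta(\chi)$ is nilpotent. By Proposition 5.1 it lifts to $T_{i+1}$. This proves the claim. ∎

*Proof of Theorem C.* Localize at the minimal prime, so that $A$ is primary. It has a point because it is nonzero. Let $Q$ be the localization of $A\otimes_{\mathbb F_p}\Bbbk$ at its unique minimal homogeneous prime. Then $\pi_*Q$ is faithfully flat over $\pi_*A$, so every point of $A$ lifts to $Q$ by Lemma 2.1(b). Apply Theorem 6.1. ∎

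## 7. Primary algebras over the sphere

**Theorem 7.1.** *Let $A$ be a $p$-local commutative ring and $Q$ a primary $\mathbb E_6$-$A$-algebra in which $p$ is nilpotent. Assume that $\pi_*Q$ is concentrated in finitely many degrees or has a unit of nonzero degree. Then all points of $Q$ restrict to the same point of $A$.*

*Proof.* The points of the $p$-local sphere are given by the Morava $K$-theories $K(n)$, for $0\le n\le\infty$ [Ba20a, §5]. So each point of $Q$ has a height $n\ge1$.

**Case 1: all points have infinite height.** Then $Q\otimes V$ is constant for every finite spectrum $V$, and $Q\to Q\otimes\mathbb F_p$ is monic everywhere. Put $\Lambda=H_*(Q;\mathbb F_p)$.

Let $B$ be a point of $Q$ and let $s\in\operatorname{Mon}(B)$. We claim that the ideal $J=\ker H_*(s)\subseteq\Lambda$ is nil. It is proper by Lemma 2.1(a).

Let $P_*$ be the dual Steenrod algebra modulo its nilradical. This is a connected polynomial Hopf algebra, so $\sqrt J$ and $\sqrt0$ are $P_*$-subcomodules of $\Lambda$. If they differ, their quotient contains a nonzero primitive, represented by some $\phi\in\sqrt J$. The two images of $\phi$ in $\pi_*(Q\otimes\mathbb F_p\otimes\mathbb F_p)$ differ by a nilpotent element. After raising $\phi$ to a $p$-power, we may assume that
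$$\phi\in J,\qquad \phi\otimes1=1\otimes\phi,\qquad \phi\text{ is even and not nilpotent}.$$

Suppose that $\pi_*Q$ is concentrated in finitely many degrees. Then the spectrum $Q$ is a finite extension of $\mathbb F_p$-modules, so Lemma 3.1 applies to $D=Q\otimes\mathbb F_p$. A power of $\phi$ comes from $\pi_*Q$ and is therefore a unit. This contradicts $J\ne\Lambda$.

Suppose instead that $\pi_*Q$ has a unit of nonzero degree. Taking a power of $\phi$ and multiplying by a unit, we may assume $|\phi|=0$. For a finite skeleton $V$ of $\mathbb F_p$, the maps $1,\phi\colon Q\to Q\otimes\mathbb F_p$ lift to $g,h\colon Q\to Q\otimes V$ with $g\otimes h=h\otimes g$. Since $h$ is not $\otimes$-nilpotent, Proposition 4.2 makes it monic at every point. The same holds for all larger skeleta, so $\phi$ is monic at $B$. Then $\phi\otimes s\ne0$, which contradicts $\phi\in J$.

This proves the claim. Let $\widetilde Q$ be the localization of $Q\otimes\Bbbk$ at a minimal homogeneous prime of $\Lambda[u^{\pm1}]$. It is primary. By the claim, every $s\in\operatorname{Mon}(B)$ remains nonzero over $\widetilde Q$. So every point of $Q$ lifts to $\widetilde Q$, and Theorem 6.1 for $A\otimes\Bbbk$ finishes this case.

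**Case 2: some point has finite height.** Let $n$ be the least height that occurs. By [HS], there is a type $n$ complex $V$ with a $v_n$-self-map $v$ of positive even degree such that $v\otimes1=1\otimes v$.

The module $Q\otimes V$ is nonzero everywhere. By Lemma 3.1, a power of $v$ acts on it as some $r\in\pi_*Q$. This $r$ is invertible at points of height $n$ and nilpotent at all others. As $Q$ is primary, $r$ is a unit and all points have height $n$. Let $Z$ be their image among the points of $A$.

*The object $\bar{\mathbb 1}$ is simple at every $B\in Z$.* Otherwise, some map $f\colon y\to A$ of perfect modules is neither zero nor epic at $B$. Then $g\colon A\to\operatorname{cone}f$ and $f^\vee$ are both nilpotent at $B$. So there are $s\in\operatorname{Mon}(B)$ and $j$ with
$$s\otimes g^{\otimes j}=0,\qquad s\otimes(f^\vee)^{\otimes j}=0.\tag{7.1}$$

We use the main technical theorem of Burklund–Schlank–Yuan [BSY, §5]. It gives a perfect $\mathbb F_p$-algebra $k$ of Krull dimension zero and a map $L_{T(n)}A\to E=E_n(k)$ of commutative rings that detects $\otimes$-nilpotence of maps between compact $T(n)$-local modules.

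The telescope $A\otimes v^{-1}V$ is nonzero at $B$. So $s\otimes V$ is not nilpotent $T(n)$-locally, and hence is not nilpotent over $E$. By Lemma 2.1(b), $E$ has a point $B'$ at which $s$ is monic and $V$ is nonzero. The prime of $\pi_*E$ under $B'$ contains the regular sequence $p,u_1,\ldots,u_{n-1}$. Localize $E$ at this prime.

The perfect module $K=E/(p,u_1,\ldots,u_{n-1})$ is nonzero at $B'$. It is a homotopy $E$-algebra [St, Proposition 3.1], and $\pi_*K$ is a graded field. Therefore $f\otimes K$ is zero or split epic, so $f$ is zero or epic at $B'$. Thus $g$ or $f^\vee$ is monic at $B'$, which contradicts (7.1).

*Every map $h\colon\Sigma^dA\to y$ to a finite cell module is zero on all of $Z$ or monic on all of $Z$.* We induct on the number of cells of $y$, the case of no cells being trivial.

By induction, each attaching map of $y$ is zero on all of $Z$ or monic on all of $Z$. Hence $\bar y$ has a finite composition series whose factors are shifts of $\bar{\mathbb 1}$. The numbers of even and odd factors are independent of the point; for $p=2$ we count only their sum. These numbers determine which $S_P(\bar y)$ vanish. So $y\otimes_AQ$ is constant.

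After shifting, let $g\colon A\to y$ be the bottom cell. The inductive hypothesis applies to the dual of the fibre of $g$. So $g$ is zero everywhere on $Z$ or monic everywhere on $Z$. The hypothesis also applies to the composite $h'\colon\Sigma^dA\to y/A$.

If $h'$ is monic everywhere, so is $h$. If $h'$ and $g$ are zero everywhere, so is $h$. In the remaining case, $g$ is monic and $\bar h$ is a multiple of $\bar g$ at every point. Put $m=|r|$, and apply Proposition 4.2 over $Q$ to $g^{\otimes m}$ and $r^{-d}h^{\otimes m}$. Then $h$ is nilpotent everywhere on $Z$ or nowhere. Since $\bar{\mathbb 1}$ is simple, nilpotent means zero. This completes the induction.

Every perfect module is a retract of a finite cell module. So $\operatorname{Mon}(B)$ is independent of $B\in Z$, and $Z$ is a single point. ∎

## 8. Proof of Theorem A

Fix a homogeneous prime $\mathfrak p$ and localize $A$ at it. We show that $\rho^{-1}(\mathfrak p)$ is a single point. If the residue characteristic is zero, then $A$ is rational, and this is Mathew's thick subcategory theorem [Ma]. So assume $p\in\mathfrak p$.

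Choose even elements $r_1,\ldots,r_c$ generating an ideal with radical $\mathfrak p$. By Burklund's theorem,
$$Q=\bigotimes_jA/r_j^{14}$$
is an $\mathbb E_6$-$A$-algebra. It is nonzero by Nakayama, its homotopy has finite length, and its support is $\rho^{-1}(\mathfrak p)$.

So $Q$ is a finite product of primary algebras $Q_a$, each satisfying the hypotheses of Theorem 7.1. Each $Q_a$ is therefore a perfect $A$-module that is nonzero at exactly one point of $A$.

Suppose that these points are not all equal. Factors belonging to different points have zero tensor product. So $\rho^{-1}(\mathfrak p)=Y_1\sqcup Y_2$, with both $Y_i$ closed and nonempty. Every perfect module $M$ supported in this fibre splits accordingly [Ba07, Theorem 2.11]. The projection $e_M$ onto its $Y_1$-part is natural, since there are no nonzero maps between modules with disjoint supports.

Take $M=\bigotimes_jA/r_j^2$. Let $y$ be perfect, and let $r^b$ kill the $r$-power torsion of $\pi_*y$. Then the unital transition map $y/r^{b+2}\to y/r^2$, which is $r^b$ on the top cell, sends homotopy into the image of $\pi_*y$.

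Apply this successively to $r_1,\ldots,r_c$. We get a Koszul module $M'$ and a unital map $M'\to M$ that sends $\pi_*M'$ into $\pi_*A\cdot1$. By naturality, $e_M(1)=a\cdot1$ for some $a\in\pi_0A$.

The unit of $M$ is monic at every point over $\mathfrak p$, since each $r_j^2$ is zero there. At a point over $Y_1$ we get $1-a\in\mathfrak p$. At a point over $Y_2$ we get $a\in\mathfrak p$. This contradiction shows that the fibre is a single point. Hence $\rho$ is bijective.

Finally, let $x$ be perfect. If $x_{\mathfrak p}\ne0$, then its tensor product with a Koszul module for $\mathfrak p$ is nonzero by Nakayama. So $\operatorname{supp}x$ contains the point over $\mathfrak p$. The converse is clear. Thus $\rho(\operatorname{supp}x)=V(\operatorname{Ann}\pi_*x)$, which is closed. Supports form a basis of closed sets, so $\rho$ is a homeomorphism. The classification of thick subcategories follows from [Ba05, Theorem 4.10]. ∎

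## 9. Proof of Theorem B

(1) The colimit $\mathcal O=\bigoplus_\gamma L(\gamma)$ is a commutative algebra in $\operatorname{Ind}\mathcal C$, and $\mathcal O\otimes L(\gamma)\simeq\mathcal O$. Hence $\mathcal O$ generates its module category. So compact $\mathcal O$-modules form $\operatorname{Perf}(A)$ for a commutative ring $A$ with $\pi_*A=R$.

The functor $U=\mathcal O\otimes-$ is faithful, because $\mathbb 1$ is a summand of $\mathcal O$. By [Ba18, Theorem 1.3], every prime $\mathcal P$ of $\mathcal T$ therefore has the form $U^{-1}\mathcal P'$.

As in [DS, §4.1], homogeneous ideals of $\mathcal R$ are the $(\mathbb Z\times G)$-homogeneous ideals of $R$. Under this identification, $\rho^{\mathcal R}(\mathcal P)$ is the largest such ideal contained in $\rho(\mathcal P')$. For $x\in\mathcal T$, the ideal $I(x)=\operatorname{Ann}\pi_*Ux$ is $(\mathbb Z\times G)$-homogeneous. Theorem A gives
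$$x\notin\mathcal P\iff I(x)\subseteq\rho(\mathcal P')\iff I(x)\subseteq\rho^{\mathcal R}(\mathcal P).$$
So $\rho^{\mathcal R}$ is a topological embedding.

Given a prime $\mathfrak p$ of $\mathcal R$, choose a $\mathbb Z$-homogeneous prime of $R$ that contains $\mathfrak p$ and avoids the multiplicative set of multihomogeneous elements outside $\mathfrak p$. By Theorem A it is some $\rho(\mathcal P')$, and then $\rho^{\mathcal R}(U^{-1}\mathcal P')=\mathfrak p$. So $\rho^{\mathcal R}$ is onto.

(2) By naturality and (1), $\rho^{\mathcal R}$ is identified with
$$\operatorname{Spc}\mathcal T\to\operatorname{Spc}(\operatorname{thick}\mathcal R).$$
Sanders [Sa, Theorem 1.1 and the following paragraph] proves that a fully faithful geometric functor induces a map of spectra with connected fibres, which is a topological quotient if either space is Noetherian. Apply this to the Ind-completions. ∎
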